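\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\comp}{comp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\WFh{\WF_h}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cA{\mathcal A}
\def\cM{\mathcal M}
\def\bU{\mathbf U}
\def\bM{\mathbf M}
\def\gopt{\gamma_{\mathrm{opt}}}

\title{Wider spectral gaps for normally hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

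\begin{abstract}
The known resonance free strip for a symplectic normally hyperbolic trapped set has width
one half of the minimal transversal expansion rate. We show that instability of the flow
inside the trapped set widens this strip. For partially hyperbolic flows we obtain an explicit
width, given by a variational formula which dominates both the known gap and the pressure gap.
For a strict gain, instability is needed only along the least expanding trajectories, and the gain
occurs even for some integrable flows. We also prove upper bounds on the gap. They decide when the
known strip is optimal for four-dimensional trapped sets whose least expanding trajectories form a hyperbolic set.
\end{abstract}

\maketitle

\addtocounter{section}{1}
\addcontentsline{toc}{section}{1. Introduction}

We study the width of the resonance free strip, or \emph{spectral gap}, produced by a normally
hyperbolic trapped set $K$. In applications to black holes and to contact Anosov flows,
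this width gives the rate of exponential decay at high frequency.

Wunsch and Zworski~\cite{wu-zw} found a strip of some positive width. Nonnenmacher and
Zworski~\cite{no-zw} showed that every width below half of the minimal transversal expansion rate is
allowed, as Tsujii~\cite{ts} had done for contact Anosov flows. When $K$ has codimension~2 and smooth
incoming/outgoing tails, Dyatlov~\cite[Theorem~1]{gaps} proved the resolvent bound
\begin{equation}
  \label{e:old}
\|R(\lambda)\|=o(h^{-2}),\qquad \lambda=\cO(h),\quad \Im\lambda>-(\nu_{\min}-\eps)h/2.
\end{equation}
The width $\nu_{\min}/2$ is attained in examples~\cite{nhp}, so it cannot be increased for all
trapped sets at once. We ask whether it can be increased for a given one.

Theorem~\ref{t:formula} gives an explicit gap which takes into account the entropy and the expansion of the flow
inside $K$. It holds in any codimension and needs no regularity of the tails.
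Theorem~\ref{t:strict} gives conditions, imposed only along the least expanding trajectories, under
which~\eqref{e:old} holds with $\nu_{\min}-\eps$ replaced by a number \emph{larger} than $\nu_{\min}$.
Theorem~\ref{t:upper} bounds the gap from above, and Theorem~\ref{t:four} combines the two into a
necessary and sufficient condition.

\smallsection{Motivation}
A wave concentrated near $K$ loses mass at the local rate of transversal expansion. This rate
therefore acts as a damping for the motion inside $K$, and~\eqref{e:old} corresponds to the
least average damping. To decay that slowly, a wave has to stay near the least damped trajectories,
which it may be unable to do if they are unstable inside $K$.

For the damped wave equation on Anosov manifolds, gaps of this kind were obtained under
pressure conditions by Schenck~\cite{sc} and Nonnenmacher~\cite{no}, and on surfaces by
Jin~\cite{jin} and Dyatlov--Jin--Nonnenmacher~\cite{djn}. For transfer operators of one-dimensional
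expanding maps, Faure and Weich~\cite{fw} found a bound which in some range improves on the analogues
of both~\eqref{e:old} and the pressure gap.

\smallsection{Setup}
We use the framework of~\cite{gaps}. Let $X$ be a compact manifold and let $P,Q\in\Psi^0_h(X)$ be
self-adjoint, with classical symbols and principal symbols $p,q$. Assume that $q\geq0$ and that $q$ is bounded below by a
positive constant for large $|\xi|$. Put
$$
R(\lambda):=(P-iQ-\lambda)^{-1}:L^2(X)\to L^2(X),\qquad \varphi_t:=e^{tH_p},
$$
$$
\Gamma^0_\pm:=\{\rho\in p^{-1}(0)\mid q(\varphi_{\mp t}(\rho))=0\text{ for all }t\geq0\},\qquad
K_0:=\Gamma^0_+\cap\Gamma^0_-.
$$
We assume that $K_0\neq\emptyset$, that $\WFh(Q)\cap K_0=\emptyset$, and that
\begin{enumerate}
\item $K_0=K\cap\{p=0\}$, where $K\subset T^*X$ is a $C^\infty$ symplectic submanifold of codimension
$2d>0$ to which $H_p$ is tangent;
\item over $K_0$, the symplectic complement of $TK$ is the sum of continuous invariant subbundles $E^\pm$
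of rank $d$, and $\|d\varphi_{\mp t}|_{E^\pm}\|\leq Ce^{-\nu t}$ for some $\nu>0$ and all $t\geq 0$.
\end{enumerate}
Let $\nu_{\min}$ be the supremum of such $\nu$. The assumptions of~\cite{gaps} imply these, with $d=1$ and
the same $\nu_{\min}$. Shrinking $K$ around $K_0$, we make it flow invariant and relatively compact, with
$\overline K\cap\{p=0\}=K_0$ and with $K_\delta:=K\cap\{|p|\leq\delta\}$ compact for small $\delta$. By the cone
criterion, we may assume that $E^\pm$ extend to continuous invariant bundles on $K$.

Define $\gopt$ as the supremum of all $\gamma$ for which there exist $b,C,\delta'>0$ such that for small $h$,
\begin{equation}
  \label{e:gap}
\|R(\lambda)\|_{L^2\to L^2}\leq Ch^{-b}\quad\text{if }|\Re\lambda|\leq\delta',\ \Im\lambda\geq-\gamma h.
\end{equation}

For a flow invariant probability measure $\mu$ on $K_0$, let $H(\mu)$ be its entropy and put
$$
J_t(z):=\big|\det d\varphi_t(z)|_{E^+}\big|,\qquad
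\chi_\perp(\mu):=\int\log J_1\,d\mu,\qquad \chi_0:=\min_\mu\chi_\perp(\mu).
$$
The result of~\cite{no-zw} is $\gopt\geq\chi_0/2$, and for $d=1$ we have $\chi_0=\nu_{\min}$.
We call $\mu$ \emph{minimizing} if $\chi_\perp(\mu)=\chi_0$. Let $\cM$ be the closure of the union of
the supports of the minimizing measures. The set of \emph{least expanding trajectories} is
$$
\cA:=\Big\{z\in K_0\ \Big|\ \exists\, z_j\in K,\ z_j\to z,\ t_j\to\infty:\
\frac{\log J_{2t_j}(\varphi_{-t_j}(z_j))}{2t_j}\to\chi_0\Big\}.
$$
Both sets are compact and invariant, and $\cM\subset\cA$ by the ergodic theorem.

The flow is \emph{partially hyperbolic of rank $m\geq0$} on a compact invariant set $\Lambda\subset K_0$ if
there is a continuous invariant splitting $TK|_\Lambda=E^u\oplus E^c\oplus E^s$ with the following properties. The bundles
$E^u,E^s$ have rank $m$ and are symplectically orthogonal to $E^c$. For some $t>0$ and all $z\in\Lambda$,
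$$
|d\varphi_t\,v|\geq2\max(1,|d\varphi_t\,v'|)\quad\text{for all unit vectors }v\in E^u_z,\ v'\in E^c_z\oplus E^s_z,
$$
and the same holds for $\varphi_{-t}$ with $u,s$ exchanged. For $\mu$ supported on $\Lambda$ we then put
$\chi_u(\mu):=\int\log|\det d\varphi_1|_{E^u}|\,d\mu$. Every flow is partially hyperbolic of rank~0. A hyperbolic set
for the flow on a regular level set $K_0$ is partially hyperbolic, with $E^c$ of rank~2, since $d\varphi_t|_{E^c}$ grows
at most linearly.

\smallsection{Results}
We begin with the explicit gap.
\begin{theo}
  \label{t:formula}
Assume that the flow is partially hyperbolic of rank $m\geq0$ on $K_0$. Then
\begin{equation}
  \label{e:formula}
\gopt\ \geq\ \gamma_*:=\min_\mu\ \max\Big(\frac{\chi_\perp(\mu)}2,\
\frac{\chi_\perp(\mu)+\chi_u(\mu)}2-H(\mu)\Big).
\end{equation}
\end{theo}
\noindent\textbf{Remarks}.
(i) For $m=0$ this is the known gap $\chi_0/2$. If the flow on $K_0$ is Anosov, then the minimum of the
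second expression in~\eqref{e:formula} is the pressure gap of~\cite{nz09}. The two are compared
in~\cite[\S1.1]{no-zw}, and the better of them is~\eqref{e:formula} with $\min$ and $\max$
interchanged. In~\S\ref{s:examples} we give examples where $\gamma_*$ exceeds both by an arbitrarily large factor.

(ii) We have $\gamma_*>\chi_0/2$ exactly when $H(\mu)<\chi_u(\mu)/2$ for all minimizing $\mu$.

(iii) The proof also gives a wider strip for contact Anosov flows in any dimension, see Proposition~\ref{l:contact}.

\smallskip
For a strict gain, hyperbolicity is needed only on $\cA$, and in rank~1 the entropy plays no role.
\begin{theo}
  \label{t:strict}
Assume that the flow is partially hyperbolic of rank $m\geq1$ on $\cA$, and that one of the following holds:
\begin{enumerate}
\item[(a)] $H(\mu)<\chi_u(\mu)/2$ for every minimizing measure $\mu$;
\item[(b)] $m=1$, and $\cM$ contains no $C^1$ arc tangent to $E^u$ and none tangent to $E^s$.
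\end{enumerate}
Then for each $b>1+\chi_0/(2\nu_{\min})$ there exists $\gamma>\chi_0/2$ such that~\eqref{e:gap} holds.
\end{theo}
In the setting of~\cite{gaps} one can take any $b>3/2$, so the bound~\eqref{e:old} itself extends past the line
$\Im\lambda=-\nu_{\min}h/2$. The next result shows that a gain requires both instability inside $K$ and a nonconstant
expansion rate.
\begin{theo}
  \label{t:upper}
If $\mu$ is an ergodic measure on $K_0$ for which all Lyapunov exponents of $d\varphi_t|_{TK}$ vanish, then
$\gopt\leq\chi_\perp(\mu)/2$. If all invariant measures are minimizing, then $\gopt=\chi_0/2$.
\end{theo}
In particular, $\gopt=\chi_0/2$ if the trapping is $r$-normally hyperbolic for all $r$, as it is for Kerr--de Sitter
black holes. There $\dim K=4$, and in this dimension we have the following criterion.
\begin{theo}
  \label{t:four}
Assume that $\dim K=4$, that $K_0$ is a connected regular level set of $p|_K$, and that $\cA$ is a hyperbolic set
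for the flow on $K_0$ (for instance, this flow is Anosov). Then $\gopt=\chi_0/2$ if $\chi_\perp(\mu)$ is the same for
all invariant measures $\mu$, and $\gopt>\chi_0/2$ otherwise.
\end{theo}
\noindent\textbf{Remarks}.
(i) One cannot replace $\cA$ by $\cM$ in Theorems~\ref{t:strict} and~\ref{t:four}, see~\S\ref{s:examples}.
The counterexample is analogous to that of Burq--Christianson~\cite{bc} for damped waves.

(ii) We do not determine $\gopt$ when it exceeds $\chi_0/2$. We also leave open whether there is a gain
when $m\geq2$ and (a) fails, or when the minimizing measures have nonzero exponents but $\cA$ has no
partially hyperbolic splitting.

\smallsection{Ideas of the proofs}
We cut a time interval of length $\gg\log(1/h)$ into boundedly many blocks of length $T=\tau\log(1/h)$,
where $\tau\ll1$. Wave packets move along pseudo-orbits with jumps of size about $h^{1/2}$, and during one block
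they move as under the linearized flow. This gives the factor $J_T^{-1/2}$ for each block, and hence the known gap.
Such linearization goes back to~\cite{cr} and is the basis of~\cite{no-zw,ts,fa-ts}.

The additional gain comes from the past and the future of the block. Prescribing the macroscopic itinerary
for a time $\log(1/h)$ in both directions constrains the stable and unstable coordinates at scales close to $h^{1/2}$,
where the flow is linear and the foliations are straight. A fine itinerary confines these coordinates to
points, which gives dispersion at the price of entropy. A coarse one confines them to porous sets, and the fractal
uncertainty principle of Bourgain--Dyatlov~\cite{bd} applies directly.

The division of itineraries into those which are strongly damped and a small number of others follows
Anantharaman~\cite{an}, Dyatlov--Jin~\cite{dj}, and~\cite{no,jin,djn}. The use of the fractal uncertainty principle
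for nonsmooth foliations is due to~\cite{djn,va}, and its use along the fastest direction to~\cite{dje}, see also~\cite{adm,cu}.

The estimate for one block is proved in~\S\ref{s:block}, Theorems~\ref{t:formula} and~\ref{t:strict}
in~\S\ref{s:wider}, and Theorems~\ref{t:upper} and~\ref{t:four} in~\S\ref{s:upper}.

\section{Preliminaries}
\label{s:prelim}

We refer to~\cite{e-z} for semiclassical analysis. Let $\Lambda=K_0$ in Theorem~\ref{t:formula} and $\Lambda=\cA$ in
Theorem~\ref{t:strict}. Fix a complete Riemannian metric on $T^*X$, put $f:=\dist(\cdot,K)$, and let $\pi$ be the nearest point
projection onto $K$, defined near $K_0$. Fix $\nu\in(0,\nu_{\min})$.

Multiplying $P,Q,\lambda$ by a constant multiplies all rates and entropies (including $\nu$) by this constant, and
does not affect the theorems. Taking the constant large, we may assume that $e^\nu\geq10$ and that $\varphi:=\varphi_1$ satisfies
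\begin{equation}
  \label{e:normal}
\|d\varphi^{\mp1}|_{E^\pm}\|\leq e^{-\nu},\qquad
\max(f\circ\varphi,f\circ\varphi^{-1})\geq e^\nu f\qquad\text{near }K_0.
\end{equation}
(For the second inequality, linearize $\varphi^{\pm1}$ in the directions $E^+\oplus E^-$.) We may also assume that partial
hyperbolicity holds with $t=1$ and with 20 in place of 2, and that the map induced by $d\varphi$ on $m$-planes has derivative of norm at
most $1/4$ at $E^u$, and likewise for $d\varphi^{-1}$ at $E^s$.

In the definitions of $\varphi$ and of $U:=e^{-iP/h}$ we replace $P$ by a self-adjoint element of $\Psi_h^{\comp}(X)$ equal to it
microlocally near $\overline K$. Let $e^L\geq 10$ be a Lipschitz constant for $\varphi^{\pm1}$.

We use small parameters $\tau,\eps,\delta$, chosen in this order with $\eps\ll\tau$, and then let $h\to0$. Constants $C$ do not depend on these
parameters, on $h$, or on the number of blocks $N$. Put
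$$
\begin{gathered}
r:=h^{1/2-\eps},\qquad T:=\lfloor\tau\log(1/h)\rfloor,\qquad r_0:=e^{LT}r,\qquad r_1:=4e^{2LT}r,\\
n_1:=\lceil\log(1/h)\rceil,\qquad n_2:=\lfloor\log(1/h)/(10L)\rfloor.
\end{gathered}
$$
We take $\tau$ so small that each of the finitely many factors $e^{CT}h^{-C\eps}$ below is dominated by the fixed power of $h$
with which it is compared. For example, $r_1^2\ll r$. All sets are Borel.

\subsection{Wave packets}

Cover $X$ by finitely many charts $X_j\simeq\mathbb R^{\dim X}$, and identify $L^2(X_j)$ unitarily with $L^2(\mathbb R^{\dim X})$.
In a chart, let $g_\rho$ be the normalized Gaussian coherent state at $\rho$. The transform
$\mathcal Bu(\rho):=(2\pi h)^{-\dim X/2}\langle u,g_\rho\rangle$ is an isometry. Take real $\phi_j\in C_0^\infty(X_j)$ with $\sum\phi_j^2=1$ and put
$$
\cT u:=(\mathcal B(\phi_ju))_j,\qquad \bU:=\cT U\cT^*.
$$
Then $\cT$ maps $L^2(X)$ isometrically into vector valued $L^2$ functions on $T^*X$, and $\bU^k=\cT U^k\cT^*$ for $k\geq1$.

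We use the standard localization of wave packets, which follows by nonstationary phase. If $c>0$ is fixed, $|t|\leq1$, and $S$ lies in a fixed
compact set, then uniformly in $S,S'$,
\begin{equation}
  \label{e:local}
\one_{S'}\cT e^{-itP/h}\cT^*\one_S=\cO(h^\infty)\quad\text{if }\dist(\varphi_t(S),S')\geq cr.
\end{equation}
Over a compact subset of a chart, $\cT$ may be replaced by $\mathcal B$ on either side. Similarly, $A\cT^*\one_S=\cO(h^\infty)$ if $\WFh(A)$ is at a fixed
positive distance from $S$ and one of these sets is bounded.

A \emph{chain} is a sequence $(\rho_k)$ of length $\cO(\log(1/h))$ such that $\dist(\rho_{k+1},\varphi(\rho_k))<r$.
\begin{lemm}
  \label{l:chains}
Let $n=\cO(\log(1/h))$ and let $S_0$ lie in a fixed compact set. Modulo $\cO(h^\infty)$, the product
$\one_{S_n}\bU\one_{S_{n-1}}\cdots\bU\one_{S_0}$ depends only on the set of chains such that $\rho_k\in S_k$ for all $k$.
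\end{lemm}
\begin{proof}
Assume first that there are no such chains. Put $D_0:=S_0$ and $D_{k+1}:=S_{k+1}\cap\{\dist(\cdot,\varphi(D_k))<r\}$.
By~\eqref{e:local} we may successively replace each $S_k$ by $D_k$. Since $D_n=\emptyset$, the product is $\cO(h^\infty)$.

If $(S_k)$ and $(S'_k)$ admit the same chains, replace the sets of either sequence by $S_k\cap S'_k$, one at a time. Each difference is a
product which admits no chains.
\end{proof}

\subsection{Dynamical preliminaries}
\label{s:dynamics}

Let $\rho_0,\dots,\rho_n$ be a chain near $K_0$. By~\eqref{e:normal}, the numbers $F_k:=f(\rho_k)-e^Lr$ satisfy
$F_k\leq e^{-\nu}\max(F_{k-1},F_{k+1})$ for $0<k<n$. Iterating, we get
\begin{equation}
  \label{e:convex}
f(\rho_k)\leq e^{-\nu\min(k,n-k)}\max(f(\rho_0),f(\rho_n))+e^Lr.
\end{equation}
Define
$$
\cU:=\{f<\delta,\ |p|<\delta\},\qquad Z:=\cU\cap\{f\leq2e^Lr\}.
$$
For fixed $N$ and $S_0,\dots,S_N\subset Z$, put
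$$
\bM(S_0,\dots,S_N):=\one_{S_N}\bU^T\one_{S_{N-1}}\cdots\bU^T\one_{S_0},\qquad \bM_N:=\bM(Z,\dots,Z).
$$
A chain $(\rho_k)_{0\leq k\leq NT}$ \emph{passes through} $S_0,\dots,S_N$ if $\rho_{jT}\in S_j$ for all $j$. Any chain stays within $o(1)$ of the
trajectory of each of its points for a time $2n_2\geq 6T$ in both directions, and $p$ changes by $o(1)$ along it. Thus~\eqref{e:convex} applies
to each block, and a chain through $S_0,\dots,S_N$ has $f(\rho_k)\leq2e^Lr$ for all $k$. Its projection $z_k:=\pi(\rho_k)$ satisfies
$$
z_k\in K_{3\delta},\qquad \dist(z_{k+1},\varphi(z_k))\leq Cr.
$$
Sequences in $K$ with the last property are called \emph{$K$-chains}.

We next define stable and unstable directions near $\Lambda$. The bundles $E^u,E^s$ are isotropic, since each is contracted in one time direction. Extend them to
continuous isotropic subbundles $\widetilde E^u,\widetilde E^s\subset TK$ over a small neighborhood $\widetilde\cV$ of $\Lambda$ in $K$.
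There $d\varphi$ preserves a narrow cone field around $\widetilde E^u$, and for $m$-planes $F,F'$ in the cones at nearby points $z,z'$ we have
\begin{equation}
  \label{e:graph}
\dist(d\varphi\,F,d\varphi\,F')\leq\tfrac12\dist(F,F')+C\dist(z,z').
\end{equation}
The same holds for $d\varphi^{-1}$ and $\widetilde E^s$. Fix a neighborhood $\cV\Subset\widetilde\cV$ of $\Lambda$ and put
$\cV_h:=\bigcap_{|k|\leq n_2}\varphi^k(\cV)$. On $\cV_h$ we use the splitting
$$
E^u:=d\varphi^{n_2}\widetilde E^u,\qquad E^s:=d\varphi^{-n_2}\widetilde E^s,
$$
with $E^c$ the symplectic complement of $E^u\oplus E^s$ in $TK$. Iterating~\eqref{e:graph} a small multiple of
$|\log(h+\dist(z,z'))|$ times, we find $\alpha\in(0,1/3)$ such that for $z,z'\in\cV_h$ and each of the three bundles,
\begin{equation}
  \label{e:holder}
\dist(E_z,E_{z'})\leq C(h+\dist(z,z'))^{3\alpha},\quad
\dist(d\varphi\,E_z,E_{z'})\leq C(h+\dist(\varphi(z),z'))^{3\alpha}.
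\end{equation}
We may assume that $e^{L\alpha}\leq5$. For $z\in\cV_h$ and $z'\in K$ near $z$, let $x_z(z'),\xi_z(z')\in\mathbb R^m$ be the $E^u$ and $E^s$ components of
$\exp_z^{-1}z'\in T_zK$, written in an orthonormal basis of $E^u_z$ and the symplectically dual basis of $E^s_z$.

Let $(z_k)$ be a $K$-chain in $\cV_h$ and $(z'_k)$ another $K$-chain. As long as they are close, let $a_k$ and $b_k$ be the lengths of the $E^u$ and $E^c\oplus E^s$
components of $w_k:=\exp_{z_k}^{-1}z'_k$, and put $c_k:=a_k+b_k^{1+\alpha}$. Let $m_k\geq10$ be the least expansion of $d\varphi$ on $E^u_{z_k}$. Its norm on
$E^c_{z_k}\oplus E^s_{z_k}$ is at most $m_k/10$. By Taylor's formula and~\eqref{e:holder}, each component of $w_{k+1}$ is the image of the same component of $w_k$, up to an error
$$
\cO(r+|w_k|^2+r^{3\alpha}|w_k|)=\cO(r+|w_k|^{1+3\alpha})=\cO(r+c_k^{1+\alpha}).
$$
Therefore, with $e_k:=C(r+c_k^{1+\alpha})$,
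\begin{equation}
  \label{e:recursion}
a_{k+1}\geq m_ka_k-e_k,\qquad b_{k+1}^{1+\alpha}\leq\tfrac12m_kb_k^{1+\alpha}+e_k,
\end{equation}
and if $m=1$, then also $a_{k+1}\leq m_ka_k+e_k$. If $z_0,z_0'\in B(z,Cr_1)$ for some $z\in\cV_h$, then $r_1^{1+\alpha}\ll r$ gives
\begin{equation}
  \label{e:initial}
a_0=|x_z(z_0)-x_z(z'_0)|+\cO(r),\qquad b_0^{1+\alpha}\leq r.
\end{equation}

In the next two lemmas, $z\in\cV_h$ and $\mathcal F$ is a family of $K$-chains $(z_k)_{0\leq k\leq n_1}$ in $\cV_h$ with $z_0\in B(z,2r_1)$. We let $\Omega$ be the
$Cr$-neighborhood of $\{x_z(z_0)\mid(z_k)\in\mathcal F\}$. Both lemmas also hold with time reversed and $\xi_z$ in place of $x_z$.
\begin{lemm}
  \label{l:point}
There is a constant $\eta_0>0$ such that if any two chains of $\mathcal F$ are $\eta_0$-close at all times, then $\Omega$ has diameter $\cO(r)$.
\end{lemm}
\begin{proof}
Take two chains of $\mathcal F$ and suppose that $a_k\geq C_1r+b_k^{1+\alpha}$. Then $c_k\leq2a_k$, so $e_k\leq a_k/10$ if $C_1$ is large and $\eta_0$ is small.
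By~\eqref{e:recursion}, $a_{k+1}\geq9a_k$ and
$$
C_1r+b_{k+1}^{1+\alpha}\leq\tfrac12m_ka_k+e_k\leq a_{k+1}.
$$
If the supposition held for $k=0$, we would get $a_{n_1}\geq9^{n_1}r\gg1$, which is impossible. Thus $a_0=\cO(r)$, and we use~\eqref{e:initial}.
\end{proof}
A set $\Omega\subset\mathbb R$ is \emph{$\kappa$-porous above scale $s_0$} if each interval of length $s\geq s_0$ contains an interval of length $\kappa s$
disjoint from $\Omega$. A \emph{$u$-curve} is a $C^1$ curve in $\widetilde\cV$ tangent to the cones around $\widetilde E^u$, and $s$-curves are defined similarly.
\begin{lemm}
  \label{l:porous}
Let $m=1$. There is a constant $\ell_0>0$, and for each $\eta>0$ there are $\kappa,C_\eta>0$, such that the following holds. Assume that for each $k$, the $\eta$-neighborhood
of $\{z_k\mid(z_i)\in\mathcal F\}$ contains no $u$-curve of diameter at least $\ell_0$. Then $\Omega$ is $\kappa$-porous above scale $C_\eta r$.
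\end{lemm}
\begin{proof}
For a pair of $K$-chains as in~\eqref{e:recursion}, put $G_k:=m_0\cdots m_{k-1}$. We claim that for a large constant $C_1$ and a small constant $\ell$,
the conditions $\sigma\geq\max(c_0,C_1r)$ and $G_t\sigma\leq\ell$ imply
\begin{equation}
  \label{e:linear}
c_k\leq2G_k\sigma,\qquad|a_k-G_ka_0|\leq G_k\sigma/10,\qquad0\leq k\leq t.
\end{equation}
Indeed, $c_{k+1}\leq m_kc_k+2e_k$ and $|a_{k+1}-m_ka_k|\leq e_k$. If~\eqref{e:linear} holds up to time $k$, then
$\sum_{i\leq k}2e_i/G_{i+1}\leq Cr+C\ell^\alpha\sigma\leq\sigma/10$, which gives it at time $k+1$.

Suppose that $I=[x_0,x_0+s]$, $s\geq C_\eta r$, and that every subinterval of length $\kappa s$ meets $\Omega$. We take $\kappa$ small and then $C_\eta$ large.
Then $I\subset[-Cr_1,Cr_1]$, and for each $x\in I$ there is a chain $(z^x_k)\in\mathcal F$ with $|x_z(z^x_0)-x|\leq2\kappa s$. Let $y(x):=\exp_zx$, where $I\subset\mathbb R\simeq E^u_z$.

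Define $G_k$ using the chain $z^{x_0}$, and let $t\leq n_1$ be the last time with $2G_ts\leq\ell$. By~\eqref{e:initial}, we can apply~\eqref{e:linear} with $\sigma=2s$ to compare
$z^{x_0}$ with each $z^x$ and with the trajectory of each $y(x)$. At time $k\leq t$ they all lie within $C(G_ks)^{1/2}$ of $z^{x_0}_k$. For small $\ell$, it follows that $\varphi^t(y(I))$ is a $u$-curve.
Its two endpoints have $a_t\leq0.3G_ts$ and $a_t\geq0.7G_ts$, so its diameter is at least a constant $\ell_0>0$.

By~\eqref{e:holder} and the same closeness, the expansion along each $z^x$ up to time $t$ is at most $CG_t$. Now apply~\eqref{e:linear} to $z^x$ and the trajectory of $y(x)$, with $\sigma=3\kappa s$.
We get $\dist(\varphi^t(y(x)),z^x_t)\leq C\kappa^{1/2}<\eta$ for all $x\in I$, contrary to the assumption.
\end{proof}

We finally record some ergodic theory. Put $\psi_\perp:=\log J_1$, and let $\psi_u$ be a continuous function on $K$ equal to $\log|\det d\varphi|_{\widetilde E^u}|$ near $\Lambda$.
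Averaging a $\varphi$-invariant measure on $K_0$ over $0\leq t\leq1$ gives a flow invariant one with the same entropy and the same integral of $\psi_\perp$ (and of $\psi_u$, if it is
supported on $\Lambda$). We may therefore use $\varphi$-invariant measures throughout; the minimizing ones are supported on $\cM$. Taking limits of empirical measures, we see that for small $\delta$ and $h$,
\begin{equation}
  \label{e:least}
\log J_t\geq\chi_0t-\eps T\quad\text{on }K_{3\delta},\qquad0\leq t\leq T.
\end{equation}
The map $\varphi$ is compactly supported, so it can be viewed as a $C^\infty$ diffeomorphism of a closed manifold. By Newhouse's theorem~\cite{ne}, $H(\mu)$ is then upper semicontinuous.
In particular, the minimum in~\eqref{e:formula} is attained.

\subsection{Basic estimates}

We now reduce resolvent bounds to bounds on $\bM_N$.
\begin{lemm}
  \label{l:reduction}
Let $a\geq0$ and $\gamma_1>0$. Assume that $\|\bM_N\|\leq h^{-a}e^{-\gamma_1NT}$ for each fixed $N$ and small $h$. Then~\eqref{e:gap} holds for each $\gamma<\gamma_1$, with
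$b=1+a+\gamma_1\tau+\gamma_1/\nu$.
\end{lemm}
\begin{proof}
Put $\cU':=\cU\cap\{|p|<\delta/2\}$, $M_n:=\one_{\cU'}(\bU\one_\cU)^n$, and $n_0:=\lceil\log(1/h)/(2\nu)\rceil$. Let $n\geq NT+2n_0$. In $M_n$, replace $\cU$ by $Z$ at the times
$n_0+jT$, $0\leq j\leq N$, and by $T^*X$ at the times in between. By~\eqref{e:convex} and near conservation of $p$, this does not change the set of chains. Lemma~\ref{l:chains}
gives $\|M_n\|\leq\|\bM_N\|+\cO(h^\infty)$. Since also $\|M_n\|\leq1$,
\begin{equation}
  \label{e:Mn}
\|M_n\|\leq Ch^{1-b}e^{-\gamma_1n},\qquad n=\cO(\log(1/h)).
\end{equation}

The compact sets $\varphi_{-t}(\Gamma^0_+)$ decrease to $K_0$. Hence backward trajectories of points of $\Gamma_+^0$ close to $K_0$ stay close to $K_0$, and~\eqref{e:normal} gives
$f(\rho)\leq e^{-\nu}f(\varphi(\rho))$ at such points. It follows that the compact set $\varphi^{-1}(\overline\cU)\setminus\cU$ does not meet $\Gamma^0_+$. Take $B\in\Psi^{\comp}_h$ equal to~1 microlocally near this set, with
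$\WFh(B)\cap\Gamma^0_+=\emptyset$. Let $\Im\lambda=\cO(h)$, $u\in L^2(X)$, and $v:=\one_\cU\cT u$. Duhamel's formula and~\eqref{e:local} give
\begin{equation}
  \label{e:duhamel}
v=e^{i\lambda/h}\one_\cU\bU v+\frac ih\int_0^1\one_\cU\cT e^{-it(P-\lambda)/h}(P-\lambda)u\,dt+\cO(\|Bu\|+h^\infty\|u\|).
\end{equation}
Let $\Im\lambda\geq-\gamma h$. Iterate~\eqref{e:duhamel} a large multiple of $\log(1/h)$ times, multiply by $\one_{\cU'}$, and use~\eqref{e:Mn}. If $A$ is elliptic on $K_0$ and $\WFh(A)\subset\cU'$, we obtain
\begin{equation}
  \label{e:localest}
\|Au\|\leq Ch^{-b}\|B_1(P-\lambda)u\|+Ch^{1-b}\|Bu\|+\cO(h^\infty)\|u\|,
\end{equation}
where $B_1$ is microlocalized near $K_0$, and so away from $\WFh(Q)$.

As in the proof of~\cite[Lemma~2.6]{gaps}, the elliptic estimate and propagation of singularities~\cite[Propositions~2.4 and~2.5]{zeta} give
$$
\begin{aligned}
\|Bu\|&\leq Ch^{-1}\|(P-iQ-\lambda)u\|+\cO(h^\infty)\|u\|,\\
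\|u\|&\leq Ch^{-1}\|(P-iQ-\lambda)u\|+C\|Au\|.
\end{aligned}
$$
These only use that each backward trajectory from $\WFh(B)$ reaches $\{p-iq\neq0\}$, and that every backward trajectory reaches this set or the elliptic set of $A$.
They are therefore uniform for small $|\Re\lambda|$. Together with~\eqref{e:localest} they prove~\eqref{e:gap} for $\Im\lambda=\cO(h)$, as $P-iQ-\lambda$ is Fredholm of index~0.
For $\Im\lambda\geq Ch$ we use the sharp G\aa rding inequality.
\end{proof}

\section{Estimate for one block}
\label{s:block}

An \emph{affine metaplectic operator} is the product of a phase space translation, a metaplectic operator, and a number of modulus~1.
It is unitary and quantizes an affine symplectic map.
\begin{lemm}
  \label{l:linearize}
Let $z\in K_{3\delta}$, and for each $k$ use a chart $X_j$ such that $\varphi^k(z)$ lies over $\supp\phi_j$. There are affine metaplectic operators $W_k$, quantizing the affine maps
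tangent to $\varphi$ at $\varphi^k(z)$, such that
$$
\|(U^t-W_{t-1}\cdots W_0)\cT^*\one_{B(z,Cr_1)}\|\leq h^{1/3},\qquad1\leq t\leq2T.
$$
\end{lemm}
\begin{proof}
Let $w=\cT^*\one_{B(z,Cr_1)}v$, $\|v\|=1$, and $r_2:=h^{0.45}$. By Lemma~\ref{l:chains}, $\cT U^kw$ is $\cO(h^\infty)$ outside $B(\varphi^k(z),r_2)$ for $k\leq2T$.
Let $W_k$ quantize the tangent map, and move $\varphi^k(z)$ to the origin. Microlocally near the origin, $W_k^{-1}U$ is a unitary Fourier integral operator whose canonical
transformation is tangent to the identity. Up to a factor of modulus~1, which we put into $W_k$, its kernel is
$$
(2\pi h)^{-\dim X}\int e^{i(\langle x-y,\xi\rangle+\Phi(x,\xi))/h}a(x,\xi;h)\,d\xi,
$$
where $\Phi=\cO(|(x,\xi)|^3)$, $a(0,0;h)=1+\cO(h)$, and all derivatives are bounded uniformly in $z,k$.

When applying this operator to $U^kw$, we may insert smooth cutoffs to $|x|,|\xi|\leq Cr_2$. On their support,
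$\partial^\beta(e^{i\Phi/h}a-1)=\cO(h^{-1}r_2^{3-|\beta|})$ for all $\beta$. Since $r_2\geq h^{1/2}$, the Calder\'on--Vaillancourt theorem gives
$\|(U-W_k)U^kw\|\leq Ch^{-1}r_2^3=Ch^{0.35}$. It remains to sum over $k<t$.
\end{proof}

\begin{lemm}
  \label{l:block}
For all $S,S'\subset Z$,
\begin{equation}
  \label{e:block1}
\|\one_{S'}\bU^T\one_S\|\leq h^{-C\eps}\sup_{z\in\pi(S)}J_T(z)^{-1/2}.
\end{equation}
If $\varphi^k(\pi(S))\subset\cV_h$ for $0\leq k\leq T$, then
\begin{equation}
  \label{e:block2}
\|\one_{S'}\bU^T\one_S\|\leq h^{-C\eps}\sup_{z\in\pi(S)}J_T(z)^{-1/2}\,
\big\|\one_{\Omega^+_z}(A_zx)\one_{\Omega^-_z}(hD_x)\big\|_{L^2(\mathbb R^m)\to L^2(\mathbb R^m)}+h^{1/4}.
\end{equation}
Here $A_z$ is a matrix with the same singular values as $d\varphi^T|_{E^u_z}$, and $\Omega_z^+,\Omega_z^-$ are the $Cr$-neighborhoods of
$$
x_{\varphi^T(z)}\big(\pi(S'\cap B(\varphi^T(z),r_1))\big)\quad\text{and}\quad\xi_z\big(\pi(S\cap B(z,r_1))\big).
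$$
\end{lemm}
\begin{proof}
Take a maximal $r_0$-separated set of points $z\in\pi(S)$, and partition $S$ into sets $S_z\subset B(z,2r_0)$. A chain of length $T$ from $S_z$ to $S'$ ends in
$$
S'_z:=S'\cap\varphi^T(B(z,4r_0))\subset B(\varphi^T(z),r_1).
$$
The sets $S'_z$ have bounded overlap. By Lemma~\ref{l:chains}, it suffices to estimate $\langle U^Tw,w'\rangle$ for one $z$, where $w=\cT^*\one_{S_z}v$, $w'=\cT^*\one_{S'_z}v'$, and $\|v\|=\|v'\|=1$.
By Lemma~\ref{l:linearize}, we may replace $U^T$ by $W:=W_{T-1}\cdots W_0$, with an error $h^{1/3}$.

Take affine symplectic coordinates centered at $z$ in which $(x_1,\xi_1)$ parametrize $E^+\oplus E^-$, $(x_2,\xi_2)$ parametrize $E^u\oplus E^s$, and $(x_3,\xi_3)$ parametrize $E^c$, with $x_1,x_2$ orthonormal.
Do the same at $\varphi^T(z)$ for the image of this splitting under $d\varphi^T$. By~\eqref{e:holder}, the image is $\cO(e^{CT}h^{3\alpha})$-close to the splitting at $\varphi^T(z)$.
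These coordinate changes are uniformly bounded, and we implement them by affine metaplectic operators. Then $W$ becomes the tensor product of the unitary dilation
by a matrix $A$ in $x_1$, where $|\det A|=J_T(z)$, the unitary dilation by $A_z$ in $x_2$, and a unitary operator in $x_3$.

On $S_z$ we have $\xi_1=\cO(r)$ and $\xi_2=\xi_z\circ\pi+\cO(r)$, since $f\leq Cr$ and $r_1^2\ll r$. Likewise $x_1=\cO(r)$ and $x_2=x_{\varphi^T(z)}\circ\pi+\cO(r)$ on $S'_z$. By~\eqref{e:local},
modulo $\cO(h^\infty)$ the functions $w,w'$ are superpositions of Gaussians of width comparable to $h^{1/2}$, centered within $\cO(r)$ of these sets. Hence, again modulo $\cO(h^\infty)$,
$$
w=\one_{|hD_{x_1}|\leq Cr}\one_{\Omega^-_z}(hD_{x_2})w,\qquad w'=\one_{|x_1|\leq Cr}\one_{\Omega^+_z}(x_2)w'.
$$
Therefore
$$
|\langle Ww,w'\rangle|\leq\|\one_{|Ax_1|\leq Cr}\one_{|hD_{x_1}|\leq Cr}\|\cdot\|\one_{\Omega^+_z}(A_zx_2)\one_{\Omega^-_z}(hD_{x_2})\|+\cO(h^\infty).
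$$
The first factor is at most its Hilbert--Schmidt norm, which is
\begin{equation}
  \label{e:HS}
C(r^2/h)^{d/2}|\det A|^{-1/2}=Ch^{-d\eps}J_T(z)^{-1/2}.
\end{equation}
This proves~\eqref{e:block2}. For~\eqref{e:block1}, run the same argument with $E^u=E^s=0$ and use $h^{1/4}\ll J_T^{-1/2}$.
\end{proof}

To apply this to a product, let $\widetilde S_j\subset S_j$ be the set of points $\rho_{jT}$ of all chains through $S_0,\dots,S_N$. It is relatively open in $S_j$, and Lemma~\ref{l:chains} gives
\begin{equation}
  \label{e:product}
\|\bM(S_0,\dots,S_N)\|\leq\prod_{j<N}\|\one_{\widetilde S_{j+1}}\bU^T\one_{\widetilde S_j}\|+\cO(h^\infty).
\end{equation}
Let $\cV'\Subset\cV$ be an open neighborhood of $\Lambda$ in $K$. We say that $S_0,\dots,S_N$ is \emph{confined to $\cV'$} if $\pi(\rho_k)\in\cV'$ for all chains through these sets and $T\leq k\leq(N-1)T$.
Put $N_1:=\lceil4/\tau\rceil$ and call the block $j$ \emph{interior} if $N_1\leq j<N-N_1$.

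For a confined sequence, the projected chains lie in $\cV_h$ during an interior block and for a time $n_1$ before and after it. So do the points $\varphi^k(z)$ for $z\in\pi(\widetilde S_j)$, $0\leq k\leq T$.
Thus~\eqref{e:block2} applies to each interior factor in~\eqref{e:product}, and the sets $\Omega_z^\pm$ have the form considered in Lemmas~\ref{l:point} and~\ref{l:porous}.

\section{Wider gaps}
\label{s:wider}

\subsection{Entropy and proof of Theorem~\ref{t:formula}}

For $s\geq0$ define the pressure
$$
\mathcal P_s:=\max_\mu\Big(H(\mu)+\int\psi_s\,d\mu\Big),\qquad\psi_s:=-\tfrac12\psi_u-(s+\tfrac12)\psi_\perp,
$$
where $\mu$ runs over the $\varphi$-invariant probability measures on $K_0$.
\begin{lemm}
  \label{l:pressure}
Let $s\geq0$ and $\eps_1>0$. There exists $\cV'$ such that for small $\delta$, each fixed $N$, small $h$, and all sequences confined to $\cV'$,
$$
\|\bM(S_0,\dots,S_N)\|\leq h^{-C-CN\eps}\prod_{j<N}\Big(e^{(\mathcal P_s+\eps_1)T}\sup_{\pi(S_j)}J_T^{\,s}\Big).
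$$
\end{lemm}
\begin{proof}
Write $\Sigma_T\psi:=\sum_{k<T}\psi\circ\varphi^k$ and $\dist_T(z,z'):=\max_{0\leq k<T}\dist(\varphi^k(z),\varphi^k(z'))$. Fix a small $\eta<\eta_0/3$. For $j<N$, let $\mathcal E_j\subset\pi(S_j)$ be a maximal $\eta$-separated set for
$\dist_T$. Partition $S_j$ into sets $S_{j,e}$, $e\in\mathcal E_j$, on which $\dist_T(\pi(\cdot),e)\leq\eta$. This splits $\bM(S_0,\dots,S_N)$ into polynomially many terms, indexed by $(e_0,\dots,e_{N-1})$.

Apply~\eqref{e:product} to one term. Any two of its projected chains are $3\eta$-close at all times $k<NT$. By Lemma~\ref{l:point}, for an interior block the sets $\Omega_z^\pm$ have diameter $\cO(r)$.
As in~\eqref{e:HS}, the norm on the right-hand side of~\eqref{e:block2} is then at most $Ch^{-m\eps}|\det A_z|^{-1/2}$. By~\eqref{e:graph}, the planes $d\varphi^kE^u_z$ are as close to $\widetilde E^u$ as we like if $\cV'$ is small.
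So for small $\cV'$ and $\eta$, each interior factor is at most
$$
h^{-C\eps}e^{\eps_1T/2}\exp\big(-\tfrac12\Sigma_T(\psi_\perp+\psi_u)(e_j)\big).
$$
The other factors are at most 1, so they obey the same bound multiplied by $e^{CT}$. There are at most $2N_1$ of them, which costs $h^{-C}$ in total.

It remains to sum over the $e_j$. We have
$$
\sum_{e\in\mathcal E_j}e^{-\frac12\Sigma_T(\psi_\perp+\psi_u)(e)}\leq\sup_{\pi(S_j)}J_T^{\,s}\cdot\sum_{e\in\mathcal E_j}e^{\Sigma_T\psi_s(e)}.
$$
The exponential growth rate of the last sum is at most the topological pressure of $\psi_s$ on $K_{3\delta}$. By the variational principle~\cite[Theorem~9.10]{wa} and upper semicontinuity of entropy,
this pressure tends to $\mathcal P_s$ as $\delta\to0$. The sum is therefore at most $e^{(\mathcal P_s+\eps_1/2)T}$ for small $\delta$ and $h$.
\end{proof}

We now prove Theorem~\ref{t:formula}. Here $\Lambda=K_0$, so all sequences are confined to $\cV'$ once $\delta$ is small. Split $Z$ into $\cO(T)$ sets
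$Z^i:=\{\rho\in Z\mid\lceil\log J_T(\pi(\rho))\rceil=i\}$. Then $\bM_N$ is a sum of $\cO(T^N)$ operators $\bM(Z^{i_0},\dots,Z^{i_{N-1}},Z)$. Put $I:=i_0+\dots+i_{N-1}$.
By~\eqref{e:block1} and Lemma~\ref{l:pressure}, the norm of such an operator is bounded by both
$$
h^{-CN\eps}e^{-I/2}\quad\text{and}\quad h^{-C-CN\eps}e^{sI+(\mathcal P_s+\eps_1)NT}.
$$
Take their geometric mean with the weights $1-\theta$ and $\theta:=1/(1+2s)$. The terms containing $I$ cancel, and we get
$$
\|\bM_N\|\leq h^{-C-CN\eps}e^{(\theta\mathcal P_s+\eps_1)NT}.
$$
Since $\eps_1$ and $\eps/\tau$ are arbitrarily small, Lemma~\ref{l:reduction} shows that
$$
\gopt\geq-\theta\mathcal P_s=\min_\mu\Big(\frac{\chi_\perp(\mu)}2+\theta\Big(\frac{\chi_u(\mu)}2-H(\mu)\Big)\Big)
$$
whenever the right-hand side is positive. Here $\theta\in(0,1]$ is arbitrary, and the right-hand side is continuous in $\theta\in[0,1]$. The expression being minimized is affine in $\theta$, and affine and lower
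semicontinuous in $\mu$. By the minimax theorem, the supremum over $\theta$ equals $\gamma_*$. This proves Theorem~\ref{t:formula}.

\subsection{Slow blocks and proof of Theorem~\ref{t:strict}}

Now $\Lambda=\cA$. We use the fractal uncertainty principle of~\cite{bd}, in the form for unbounded porous sets given in~\cite[\S2.4]{djn}.
\begin{prop}
  \label{l:fup}
For each $\kappa\in(0,1)$ there exist $\beta_\kappa\in(0,1)$ and $C_\kappa$ such that
$$
\|\one_{\Omega^+}(x)\one_{\Omega^-}(\tilde hD_x)\|_{L^2(\mathbb R)\to L^2(\mathbb R)}\leq C_\kappa\tilde h^{\beta_\kappa}
$$
for all $\tilde h\in(0,1]$ and all $\Omega^\pm\subset\mathbb R$ which are $\kappa$-porous above scale $\tilde h$.
\end{prop}
For a small $\sigma>0$, to be chosen after $\tau$ and before $\eps$, define the set of \emph{slow} points
$$
Z_\sigma:=\{\rho\in Z\mid J_T(\pi(\rho))\leq e^{(\chi_0+\sigma)T}\}.
$$
\begin{lemm}
  \label{l:confined}
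For each $\cV'$, the sequence $Z_\sigma,\dots,Z_\sigma,Z$ is confined to $\cV'$ if $\sigma,\eps,\delta,h$ are small enough.
\end{lemm}
\begin{proof}
Let $(z_k)$ be the projection of a chain through these sets, and let $T\leq k\leq(N-1)T$. The interval $[k-T,k+T]$ is covered by at most three slow blocks, during which the trajectory of $z_k$ is $o(1)$-close to the chain.
Applying~\eqref{e:least} to the two leftover pieces, we get
$$
\log J_{2T}(\varphi^{-T}(z_k))\leq(2\chi_0+3\sigma+3\eps)T.
$$
As $\sigma,\eps,\delta,h\to0$, every limit of such points $z_k$ lies in $\cA$, by the definition of this set.
\end{proof}

\begin{lemm}
  \label{l:slow}
Under the assumptions of Theorem~\ref{t:strict}, there exist $N_0$ and $\sigma,\beta>0$ such that for all small enough $\eps$, $\delta$, and $h$, the product with $N_0$ blocks satisfies
$$
\|\bM(Z_\sigma,\dots,Z_\sigma,Z)\|\leq h^{-CN_0\eps}e^{-(N_0\chi_0/2+\beta)T}.
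$$
\end{lemm}
\begin{proof}
Assume (a). By upper semicontinuity of entropy, as $s\to\infty$ the number $\mathcal P_s+(s+\frac12)\chi_0$ tends to the maximum of $H(\mu)-\chi_u(\mu)/2$ over minimizing measures, which is negative.
Fix $s$ and $\beta>0$ such that this number is at most $-3\beta$. Take $\cV'$ from Lemma~\ref{l:pressure} with $\eps_1=\beta$, and take $\sigma$ from Lemma~\ref{l:confined} with $s\sigma\leq\beta$.
The norm is then at most $h^{-C-CN_0\eps}e^{-(\chi_0/2+\beta)N_0T}$, and it suffices to take $N_0$ large.

Assume (b). For small $\eta>0$, the $3\eta$-neighborhood of $\cM$ contains no $u$-curve of diameter at least $\ell_0$. Otherwise, since $u$-curves are locally uniformly Lipschitz graphs, a limit of them would give a nontrivial
Lipschitz arc in $\cM$ tangent to the cones. Its forward images lie in $\cM$, grow in length, and have tangents converging uniformly to $E^u$. A limit of their subarcs would be a $C^1$ arc in $\cM$ tangent to $E^u$, contrary to (b).
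The same holds for $s$-curves. Fix such an $\eta<\ell_0/10$, and take $\kappa,C_\eta$ from Lemma~\ref{l:porous}.

Let $V_0$ be the open $\eta$-neighborhood of $\cM$ in $K$, and partition $K\setminus V_0$ into sets $V_1,\dots,V_l$ of diameter at most $\eta$. The \emph{word} of $\rho\in Z$ is the sequence $(w_k)_{0\leq k<T}$ such that
$\varphi^k(\pi(\rho))\in V_{w_k}$. As $\sigma,\delta,h\to0$, all limits of the empirical measures of slow trajectory segments are minimizing. The proportion of nonzero letters in the words of points of $Z_\sigma$ therefore tends to 0 uniformly.
Put $N_0:=2N_1+1$. By Stirling's formula, we can choose $\sigma$ so small that $Z_\sigma$ has at most $e^{\beta_\kappa T/(2N_0)}$ different words, and so that Lemma~\ref{l:confined} applies for some fixed $\cV'$.

Split each copy of $Z_\sigma$ according to words. This gives at most $e^{\beta_\kappa T/2}$ terms. For one term, at each time $k<N_0T$ all projected chains lie within $o(1)$ of a single set $V_i$. By Lemma~\ref{l:porous}, the sets $\Omega_z^\pm$
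for the interior block $j=N_1$ are $\kappa$-porous above scale $C_\eta r$. Since $|A_z|\geq10^T$ and $\eps\ll\tau$,
$$
\tilde h:=\frac{(C_\eta r)^2}{h|A_z|}\leq e^{-T}.
$$
The substitution $x=h\tilde x/(C_\eta r)$ turns $\one_{\Omega^+_z}(A_zx)\one_{\Omega^-_z}(hD_x)$ into an operator as in Proposition~\ref{l:fup}, so its norm is at most $C_\kappa e^{-\beta_\kappa T}$.
We use~\eqref{e:block2} for this block, \eqref{e:block1} for the others, and~\eqref{e:least} for all of them. By~\eqref{e:product}, each term is at most $h^{-CN_0\eps}e^{-(N_0\chi_0/2+\beta_\kappa)T}$.
Summing the terms gives the lemma with $\beta=\beta_\kappa/2$.
\end{proof}

To prove Theorem~\ref{t:strict}, split each of the first $N_0$ sets in $\bM_{N_0}$ into $Z_\sigma$ and $Z\setminus Z_\sigma$. One of the resulting terms is estimated by Lemma~\ref{l:slow}. Each of the others has a block in which~\eqref{e:block1}
gains a factor $e^{-\sigma T/2}$. With $\beta':=\min(\beta,\sigma/2,1)$, we obtain
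$$
\|\bM_{N_0}\|\leq h^{-CN_0\eps}e^{-(N_0\chi_0/2+\beta')T},\qquad\|\bM_1\|\leq h^{-C\eps}e^{-\chi_0T/2}.
$$
We now choose $\eps$ small, depending on $\tau,\beta',N_0$. Since $\bM_{N+N'}=\bM_N\bM_{N'}$, for all $N$ we have
$$
\|\bM_N\|\leq h^{-\tau}e^{-\gamma_1NT}\quad\text{whenever }\gamma_1\leq\frac{\chi_0}2+\frac{\beta'}{2N_0}.
$$
Lemma~\ref{l:reduction} gives~\eqref{e:gap} for $\gamma<\gamma_1$, with $b=1+\tau+\gamma_1\tau+\gamma_1/\nu$. Taking $\nu/\nu_{\min}$ close to 1, then $\tau$ small, and finally $\gamma_1>\chi_0/2$ close to $\chi_0/2$, we finish the proof.

\section{Upper bounds on the gap}
\label{s:upper}

After one block, a wave is almost constant in the direction $E^+$. Its mass near $K$ then cannot decay faster than the transversal expansion dictates:
\begin{lemm}
  \label{l:twostep}
Let $S\subset Z\cap\{|p|\leq\delta/2\}$ and $J>0$. Assume that $J_T(z)$ and $J_T(\varphi^{-T}(z))$ lie in $[h^\eps J,h^{-\eps}J]$ for all $z\in\pi(S)$. Then for all $v$ supported in $Z$,
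$$
\|\one_S\bU^Tv\|\leq h^{-C\eps}\big(J^{1/2}\|\one_Z\bU^{2T}v\|+e^{-\nu T}J^{-1/2}\|v\|\big).
$$
\end{lemm}
\begin{proof}
Partition $S$ into sets $S_z$ as in Lemma~\ref{l:block}. For a large constant $C_1$, put $S'_z:=Z\cap\varphi^T(B(z,C_1r_0))$, and let $v_z$ be the restriction of $v$ to $\varphi^{-T}(B(z,2C_1r_0))$. Both families of sets have bounded overlap.
By Lemma~\ref{l:chains}, we may replace $v$ by $v_z$ in $\one_{S_z}\bU^Tv$ and in $\one_{S'_z}\bU^{2T}v$. So it suffices to prove the estimate with $S_z,S'_z,v_z$ in place of $S,Z,v$, and we may assume that $\|v_z\|=1$.

At $\varphi^{-T}(z)$, $z$, and $\varphi^T(z)$, use affine symplectic coordinates $(x,\xi)$ on $E^+\oplus E^-$ and $(y,\eta)$ on $TK$. By Lemma~\ref{l:linearize}, up to errors $\cO(h^{1/3})$ the two blocks act by operators $W$ and $W'$.
These are dilations in $x$ by matrices $A$ and $A'$, tensored with metaplectic operators in $y$. Put $u:=W\one_{|hD_x|\leq Cr}\cT^*v_z$. The semiclassical Fourier transform of $u$ in $x$ is supported in a centered ellipsoid of volume
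$Cr^d/|\det A|$ and of diameter at most $Ce^{-\nu T}r$. By the Cauchy--Schwarz inequality,
$$
r^{1+d/2}\sup_x\|\partial_xu(x,\cdot)\|_{L^2_y}\leq h^{-C\eps}e^{-\nu T}J^{-1/2}.
$$
Let $G:=\mathcal B_y^*\one_{|(y,\eta)|\leq Cr_0}\mathcal B_y$, acting in $y$ only, and fix a small $c>0$. Comparing the values of $Gu$ on $\{|x|\leq Cr\}$ with those on its subset $\{|A'x|\leq cr\}$, we get
$$
\|\one_{|x|\leq Cr}Gu\|\leq C|\det A'|^{1/2}\|\one_{|A'x|\leq cr}Gu\|+h^{-C\eps}e^{-\nu T}J^{-1/2}.
$$
The left-hand side is at least $\|\one_{S_z}\cT u\|-\cO(h^\infty)$.

For the right-hand side, take $0\leq\zeta\leq1$ in $C_0^\infty(\{|x|<2\})$, equal to 1 on the unit ball. The frequencies of $W'u$ in $x$ are smaller than $cr$, so
$$
\|\one_{|A'x|\leq cr}Gu\|\leq\|G'W'u\|,\qquad G':=\zeta\Big(\frac x{cr}\Big)\zeta\Big(\frac{hD_x}{cr}\Big)W'GW'^*.
$$
The operator $W'GW'^*$ acts in $y$ only and localizes to the image under $d\varphi^T$ of a ball of radius $Cr_0$. Hence $G'\cT^*(1-\one_{S'_z})=\cO(h^\infty)$ if $c$ is small and $C_1$ is large, and
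$\|G'W'u\|\leq\|\one_{S'_z}\cT W'u\|+\cO(h^\infty)$. The errors $\cO(h^{1/3})$ are absorbed because $\tau$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
In the first case put $\chi:=\chi_\perp(\mu)$. By Oseledets' theorem, there is $z_0\in K_0$ with $\log J_t(z_0)=\chi t+o(t)$ and $\|(d\varphi_t(z_0)|_{TK})^{\pm1}\|=e^{o(t)}$ as $t\to\infty$.
Between any two times in an interval $[0,\cO(\log(1/h))]$, the differential on $TK$ along this trajectory has norm $h^{-o(1)}$. So $K$-chains starting within $Cr$ of $z_0$ stay within $h^{-o(1)}r$ of the trajectory.
In the second case put $\chi:=\chi_0$ and take any $z_0\in K_0$.

Let $D_j$ be the set of endpoints of the chains through $B(z_0,r),Z,\dots,Z$ with $j\geq1$ blocks. In both cases, for fixed $j$ and small $h$, Lemma~\ref{l:twostep} applies to $S=D_j$ with $J:=e^{\chi T}$. (In the second case this follows as in~\eqref{e:least}.)

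Let $g$ be the coherent state at $z_0$ and put
$$
k(t):=\frac1{2\pi h}\int_{\mathbb R}e^{it\lambda/h-\lambda^2/\sqrt h}\,d\lambda,\qquad g':=\int k(t)e^{-itP/h}g\,dt,\qquad v_0:=\one_{B(z_0,r)}\cT g'.
$$
The function $k$ is a Gaussian of integral 1 and width $h^{3/4}$, and $\|Pg\|=\cO(h^{1/2})$. Thus $g'=g+\cO(h^{1/4})$ and $v_0=\cT g'+\cO(h^\infty)$. Put $v_j:=\bM_jv_0$.

We first bound $v_N$ from below. In the coordinates of the last proof, the Gaussian $Wg$ has norm at least $C^{-1}J_T(z_0)^{-1/2}$ on $\{|x|\leq cr\}$, and its frequencies in $x$ are smaller than $cr$ modulo $\cO(h^\infty)$.
Hence $\|v_1\|\geq h^{C\eps}J^{-1/2}\|v_0\|$. By Lemma~\ref{l:chains} and~\eqref{e:convex}, modulo $\cO(h^\infty)$ we have $v_j=\one_{D_j}\bU^Tv_{j-1}$ and $v_{j+1}=\one_Z\bU^{2T}v_{j-1}$. So Lemma~\ref{l:twostep} gives
$$
\|v_j\|\leq h^{-C\eps}\big(J^{1/2}\|v_{j+1}\|+e^{-\nu T}J^{-1/2}\|v_{j-1}\|\big)+\cO(h^\infty).
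$$
Since $h^{-2C\eps}e^{-\nu T}\to0$, induction shows that $\|v_{j+1}\|\geq\frac12h^{C\eps}J^{-1/2}\|v_j\|$. Therefore
\begin{equation}
  \label{e:lower}
\|v_N\|\geq h^{CN\eps}e^{-\chi NT/2}.
\end{equation}

Now assume~\eqref{e:gap} with $\gamma>0$, and put $u(\lambda):=R(\lambda)e^{iP/(2h)}g$. Backward trajectories from $\WFh(B)$ avoid $K_0$, which contains the wavefront set of $e^{iP/(2h)}g$. By propagation of singularities,
$Bu(\lambda)=\cO(h^\infty)$ for real $\lambda\in[-\delta',\delta']$, once $\delta'$ is small. For $n\in\mathbb Z$, $n=\cO(\log(1/h))$, put
$$
w_n:=\frac1{2\pi i}\int_{-\delta'}^{\delta'}e^{-i(n+1/2)\lambda/h-\lambda^2/\sqrt h}\,\one_\cU\cT u(\lambda)\,d\lambda.
$$
Moving the contour to $\Im\lambda=-\gamma h$ or to $\Im\lambda=h$, we get $\|w_n\|\leq C'h^{-b}e^{-\gamma n}$ for $n\geq0$ and $\|w_n\|\leq C'h^{-b}e^{-|n|}$ for $n<0$. By~\eqref{e:duhamel}, modulo $\cO(h^\infty)$,
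$$
w_n=\one_\cU\bU w_{n-1}\quad(n\neq0),\qquad w_0=\one_\cU\bU w_{-1}+v_0.
$$
Starting from a large negative multiple of $\log(1/h)$, we see that $w_{-1}=\cO(h^\infty)$. Thus $w_n=(\one_\cU\bU)^nv_0+\cO(h^\infty)$ for $n\geq0$, and Lemma~\ref{l:chains} gives $v_N=\one_Zw_{NT}+\cO(h^\infty)$.
Comparing with~\eqref{e:lower} for large $N$, we find $\gamma\leq\chi/2+C\eps/\tau$. Letting $\eps\to0$, we get $\gopt\leq\chi/2$. The inequality $\gopt\geq\chi_0/2$ is Theorem~\ref{t:formula} with $m=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:four}]
If $\chi_\perp$ is constant, we use Theorem~\ref{t:upper}. Otherwise it suffices to verify condition (b) of Theorem~\ref{t:strict}. The flow on the three-dimensional manifold $K_0$ preserves a volume form, so $m=1$.

Suppose that $\cM$ contains an arc tangent to $E^u$; the case of $E^s$ is symmetric. The arc is contracted exponentially in the past, so it lies in an unstable leaf. Taking limits of its forward images, we see that the compact invariant set
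$\cM'$ of points whose whole unstable leaf lies in $\cM$ is nonempty. Since $\cM'$ is hyperbolic and a union of unstable leaves, its local stable leaves fill a neighborhood of it. By Poincar\'e recurrence this neighborhood lies in $\cM'$.
As $K_0$ is connected, $\cM=K_0$ and the flow is Anosov.

The function $\psi_\perp-\chi_0$ is H\"older continuous on $K_0$, since $E^+$ is, and it has nonnegative integral over each closed orbit. By the theorem of Lopes--Thieullen~\cite{lt}, for such a function there is a continuous $V$ with
$$
\int_0^1(\psi_\perp-\chi_0)\circ\varphi_t\,dt-(V\circ\varphi_1-V)\geq0.
$$
The left-hand side has integral zero against each minimizing measure, so it vanishes on $\cM=K_0$. Then $\chi_\perp$ is constant, a contradiction.
\end{proof}

\section{Examples}
\label{s:examples}

Let $\Sigma$ be a closed surface and $X=\Sigma_y\times\mathbb S^1_x$. Near $\{x=\xi=0,\ p_\Sigma=0\}$, put
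$$
p=p_\Sigma(y,\eta)+c(y,\eta)\,x\xi,\qquad c>0.
$$
Cut $p$ off and add an absorbing operator as in~\cite[\S5]{gaps}. All assumptions of~\cite{gaps} hold, with $\Gamma_+=\{\xi=0\}$ and $\Gamma_-=\{x=0\}$. The flow on $K$ is that of $p_\Sigma$, and $\chi_\perp(\mu)=\int c\,d\mu$.

\smallsection{A large gain}
Let $\Sigma$ be hyperbolic and $p_\Sigma=|\eta|-1$, so that $\chi_u\equiv1$. Take $c=\nu_0+c_1$, where $0<\nu_0\leq1/2$, $0\leq c_1\leq1/2$, and the zero set of $c_1$ on $K_0$ is one closed orbit. Then $\nu_{\min}=\nu_0$.
The pressure bound gives no gap, since the Liouville measure has entropy~1. However, Theorem~\ref{t:formula} gives
$$
\gopt\geq\frac12\min_\mu\Big(\int c_1\,d\mu+\max(0,1-2H(\mu))\Big)>0,
$$
and the right-hand side does not depend on $\nu_0$. Thus $\gopt/\nu_{\min}\to\infty$ as $\nu_0\to0$.

\smallsection{Two integrable flows}
Let $\Sigma=\mathbb R^2/(2\pi\mathbb Z)^2$ and
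$$
p_\Sigma=\tfrac12|\eta|^2+\cos(ky_1)-2,\qquad c=2-\cos y_1,\qquad k\in\{1,2\}.
$$
In both cases $\nu_{\min}=1$, and $\cM=K_0\cap\{y_1=\eta_1=0\}$ consists of two hyperbolic closed orbits.

For $k=1$ the separatrices of these orbits are homoclinic. The nearby invariant tori carry ergodic measures with zero Lyapunov exponents in $K$ and with $\chi_\perp$ arbitrarily close to~1. By Theorem~\ref{t:upper}, $\gopt=1/2$.

For $k=2$ the separatrices lead to $\{y_1=\pi\}$, where $c=3$, and nearby trajectories alternate between equally long stays near $y_1=0$ and near $y_1=\pi$. If the averages of $c$ over long segments tend to 1, the midpoints of the segments must
therefore tend to $\cM$. So $\cA=\cM$, and Theorem~\ref{t:strict} gives $\gopt>1/2$.

\smallsection{Contact Anosov flows}
Let $\Xi$ be the Reeb field of a contact form $\vartheta$ on $X$, and assume that its flow is Anosov. Its Pollicott--Ruelle resonances are the $\omega\in\mathbb C$ for which $-i\Xi u=\omega u$ has a nonzero solution with $\WF(u)\subset E_u^*$,
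in the notation of~\cite{zeta}. Let $\chi_u(\mu)$ be the sum of the positive Lyapunov exponents of an invariant measure $\mu$, integrated against $\mu$. The gap in~\cite{ts,no-zw} is $\min_\mu\chi_u(\mu)/2$.
\begin{prop}
  \label{l:contact}
There are only finitely many resonances with $\Im\omega\geq-\gamma$, provided that
$$
\gamma<\min_\mu\ \max\big(\chi_u(\mu)/2,\ \chi_u(\mu)-H(\mu)\big).
$$
\end{prop}
\begin{proof}
The resonances form a discrete subset of $\{\Im\omega\leq0\}$, symmetric under $\omega\mapsto-\bar\omega$. It thus suffices to exclude those with $h:=1/\Re\omega$ small and positive. Put $P:=-ih\Xi-1$ and $\lambda:=ih\Im\omega$, so that $(P-\lambda)u=0$.
By~\cite[\S9.1]{no-zw}, the manifold $K=\{s\vartheta\mid s>0\}$ is symplectic and normally hyperbolic, the flow on $K_0\simeq X$ is the given one, and $\chi_\perp=\chi_u$.

Put $\Gamma^0_+:=\vartheta+E_u^*$. Backward trajectories of its points close to $K_0$ stay close to $K_0$. Apart from this fact, the proof of~\eqref{e:localest} is microlocal near $K_0$. By the proof of Theorem~\ref{t:formula}, that estimate holds for $\gamma<\gamma_*$,
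and we apply it to a compact microlocal cutoff of $u$.

Normalize $u$ in $H_h^{-s}(X)$, with $s$ large. The elliptic, propagation, and radial estimates of~\cite[Propositions~2.4--2.7]{zeta} give $Bu=\cO(h^\infty)$, by the estimate at the source $E_s^*$, and $1\leq C\|Au\|$, by the estimate at the sink $E_u^*$ as well.
For small $h$ this contradicts~\eqref{e:localest}.
\end{proof}

\end{document}
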